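# Scalar Effective Field Theories from Soft Limits, to All Orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine every local theory of massless scalars whose tree amplitudes vanish as the $\sigma$-th power of a soft momentum. The result holds for every $\sigma\ge1$, every dimension $d\ge4$ and any number of flavors. No power counting or flavor structure is assumed, and all higher-derivative interactions are included. Up to field redefinitions, each such theory is a decoupled sum of theories from four explicit families: polynomial shift theories, sigma models on symmetric spaces, Dirac-Born-Infeld branes and special Galileons. Soft behavior is therefore equivalent to a nonlinear symmetry at all orders. For one scalar, the soft bootstrap meets no obstruction beyond six points.

## Introduction

Soft theorems are usually deduced from symmetries. Cheung, Kampf, Novotný and Trnka [1] proposed starting instead from the condition

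$$A_n={\cal O}(z^\sigma),\qquad p_i=zq\to0, \tag{1}$$

and asking which theories obey it. They also fixed the power counting $\rho=(D-2)/(n-2)$, where $D$ is the degree of $A_n$ in momenta. In four dimensions they recovered Dirac-Born-Infeld (DBI) theory and the Galileon, and found evidence for the special Galileon, whose symmetry was identified in [3].

The broadest amplitude classification since then is the periodic table of [2]. It bounds $\sigma$ and the leading valency at fixed $\rho$, enumerates single-scalar and flavor-ordered theories in $d=3,4,5$, and leaves theories with several values of $\rho$ open. General flavors have been studied at Galileon power counting [4], and individual higher-derivative terms have been tested at low multiplicity [5]. Such tests give only necessary conditions. The Lie-algebraic classifications [6,7] assume a symmetry from the outset. For $\sigma=1$, Eq. (1) is known to single out symmetric spaces [8]. For larger $\sigma$, it has been argued that soft limits and symmetries cease to be equivalent beyond leading order [9,10].

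In this letter we solve Eq. (1) completely. Write $G=\det(p_i\cdot p_j)_{i,j<n}$, which vanishes for $n>d+1$. For $n=d+1$ only, write $E=\epsilon(p_1,\dots,p_d)$, so that $E^2=\pm G$. Let ${\cal D}_m$ be the Lorentz invariant polynomials that can be written with at least $m$ powers of each of $p_1,\dots,p_n$ in every term, with no condition if $m\le0$. The basic vertices are

$$G^kU\quad(U\in{\cal D}_{\sigma-2k}),\qquad EG^kU\quad(U\in{\cal D}_{\sigma-2k-1}),\qquad k\ge0. \tag{2}$$

**Theorem.** *Let $d\ge4$ and $\sigma\ge1$. A theory of $N$ real massless scalars obeys Eq. (1) on every leg of every tree amplitude if and only if a local field redefinition turns it into a sum of decoupled theories from Table I with that value of $\sigma$. All couplings in the table are arbitrary.*

| $\sigma$ | Seed | Additional $n$-field terms, $4\le n\le d+1$ |
|---|---|---|
| any | Free fields | Vertices (2) |
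| 1 | Sigma model on a symmetric space | Wess-Zumino-Witten ($n=d+1$) |
| 2 | DBI, any $N$ | Lovelock (even $n$); DBI-Galileon (odd $n$, $N=1$); normal-bundle Chern-Simons (even $n=d+1$) |
| 3 | Special Galileon, $N=1$ | Lovelock (even $n$); Wess-Zumino terms (12) ($n=d+1$) |

*Table I. Each row also admits every covariant operator with at least four fields. These operators and the listed terms are defined below.*

The seeds and most of the additional terms are known. In particular, products like (2) appear in the construction of polynomial shift invariants [11]. The new result is that the list is complete. The terms (12) are also new to our knowledge.

We first find all soft contact terms. We then derive a sum rule that restricts the four-point amplitude. Finally we show that every surviving term has a symmetric completion.

## Amplitudes from Contact Terms

### Definition of Theories

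A theory is a real, Lorentz invariant Lagrangian $\frac12\partial\phi^a\cdot\partial\phi^a+\dots$, given as a formal series in fields and derivatives. Parity may be violated. Eq. (1) is imposed on each homogeneous part of each amplitude, and it includes $A_3=0$.

A vertex that vanishes on shell is proportional to the free field equation. A local field redefinition removes it, preserves the tree amplitudes, and otherwise changes only vertices with more legs. A cubic vertex is a polynomial in the three $p_i^2$, so we may remove all cubic vertices. Higher-derivative quadratic terms are removed by a linear redefinition.

Suppose flavor space splits into orthogonal subspaces with no mixed amplitudes. Then the mixed vertex with fewest legs vanishes on shell, and we can remove all mixed vertices in turn. We therefore assume that the theory is *connected*, meaning that there is no such splitting.

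### Definition of Soft Limit

Let $S=\mathbb C[p]/(p^2)$ and $P=\sum_ip_i$. On-shell polynomials form the ring $R_n=S^{\otimes n}/(P)$ of the complex kinematic variety $X_n$ (see also [12]).

The equations $P=0$ have independent differentials wherever the momenta are nonzero and not all collinear. The collinear locus has dimension $d+n-3$. Hence for $n\ge3$ and $d\ge3$ these equations have codimension $d$. For $d\ge4$, $R_n$ is a generically smooth complete intersection, so it is reduced. If also $n\ge4$, the singular locus has codimension at least two, so the cone $X_n$ is normal and irreducible.

Near a point where $p_i=0$ and the other momenta are nonzero and not all collinear, $X_n$ is the product of the null cone with $X_{n-1}$. Eq. (1) means that the Taylor series in $p_i$ starts at order $\sigma$ or later. We require this at generic such points. By continuity it then holds at all such points where no propagator vanishes. We call such an amplitude *soft*.

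Let $I_i$ be the ideal generated by the components of $p_i$, and let $Q$ be $S$ modulo polynomials of degree at least $\sigma$. For $n\ge4$, the ring $R_n/I_i^\sigma$ is the quotient of the Cohen-Macaulay ring $Q\otimes S^{\otimes(n-1)}$ by the regular sequence $P$. It therefore has no embedded components [13]. Thus a polynomial is soft exactly when it lies in $\bigcap_iI_i^\sigma$.

### Results

**Lemma 1.** *Let $f$ be a soft Lorentz invariant polynomial of degree $D$, with $n\ge5$. If $D\ge n\sigma$ or $n>d+1$, then $f\in{\cal D}_\sigma$. Otherwise $f$ is a sum of terms (2) with parity-even $U$.*

**Case: $D\ge n\sigma$ or $n>d+1$**

We show, for every $d\ge3$, that in these degrees

$$\bigcap_iI_i^\sigma=\prod_iI_i^\sigma\quad\text{in }R_n. \tag{3}$$

The off-shell analogue follows from a theorem of Conca and Herzog [14]. Here we must handle the relations $p_i^2=0$.

Tensor together $n$ copies of the complex $S\to Q$. This gives a complex $Y^0\to\dots\to Y^n$, where $Y^k$ is a sum of modules $Q^{\otimes k}\otimes S^{\otimes(n-k)}$. It is exact except at $Y^0$, where the kernel is $\prod_iI_i^\sigma$.

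Let $H_j(M)$ be the Koszul homology of the components of $P$ on a module $M$. It is a subquotient of $\Lambda^j\mathbb C^d\otimes M$, with $\Lambda^j$ in degree $j$, and $H_0(M)=M/PM$. We use the standard fact that on a Cohen-Macaulay ring, $H_j=0$ for $j>d-c$, where $c$ is the codimension of $P=0$ [13].

We claim that $H_{k-1}(Y^k)=0$ in degree $D$ for $2\le k\le n$. The module $Q^{\otimes k}$ has a finite filtration on whose quotients the momenta act as zero. For $k<n$ it thus suffices to show that $H_{k-1}(S^{\otimes(n-k)})=0$.

- If $n-k\ge3$, then $c=d$ and $k-1\ge1$.
- If $n-k$ is 1 or 2, then $c=d-1$, and $k-1\ge2$ because $n\ge5$.

For $k=n$, the space $\Lambda^{n-1}\mathbb C^d\otimes Q^{\otimes n}$ is zero if $n>d+1$. Otherwise its largest degree is $n-1+n(\sigma-1)<n\sigma$. This proves the claim.

Put $Z^k=\ker(Y^k\to Y^{k+1})$, so $Z^n=Y^n$. The sequences $0\to Z^k\to Y^k\to Z^{k+1}\to0$ give exact sequences

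$$H_k(Z^{k+1})\to H_{k-1}(Z^k)\to H_{k-1}(Y^k).$$

Descending from $k=n$ gives $H_1(Z^2)=0$. Hence $H_0(Z^1)=R_n/\prod_iI_i^\sigma$ injects into $H_0(Y^1)=\bigoplus_iR_n/I_i^\sigma$, which is Eq. (3). Averaging over the compact form of the Lorentz group gives $f\in{\cal D}_\sigma$.

**Case: $D<n\sigma$ and $5\le n\le d+1$**

By the fundamental theorems of invariant theory [15], the parity-even invariants of $R_n$ form a polynomial ring $\cal P$ in the independent Mandelstam variables. Parity-odd invariants exist only for $n=d+1$, where they form $E\cal P$. In $n-2$ dimensions the parity-even invariants form ${\cal P}/(G)$.

Let $f\in\cal P$ be soft with $D<n\sigma$, and restrict it to $n-2$ dimensions. There Eq. (3) holds in every degree. The product ideal has no nonzero element of degree below $n\sigma$, so the restriction vanishes. Thus $G$ divides $f$.

Now $G$ vanishes to order exactly two on each leg. Indeed, for $p_1=zq$ its leading term is $-z^2G_{n-1}q_\parallel^2$. Here $G_{n-1}$ is the Gram determinant of the hard process, which is nonzero by induction from $G_4=stu/4$, and $q_\parallel$ is the projection of $q$ onto the hard momenta.

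Orders of vanishing add, so $f/G$ has soft degree $\sigma-2$. We keep dividing until the previous case applies or no soft condition remains. The even and odd parts of a soft polynomial are separately soft, and $E$ has order exactly one. The odd part is therefore treated in the same way after division by $E$. This proves Lemma 1. ∎

**Case: $n=4$**

Here $A_4$ is a real polynomial in $s=s_{12}$ and $t=s_{13}$, with $u=-s-t$. Both variables are ${\cal O}(z)$, with independent leading coefficients. So $A_4$ is soft exactly when all its monomials $s^kt^l$ have $k+l\ge\sigma$.

Assign $s^kt^l$ the *weight* $2k+l$. Call $A_4$ *regular* if, for all flavors, every monomial has weight at least $2\sigma$. A regular amplitude satisfies the conclusion of Lemma 1, as follows.

The elements $s_{12}s_{34}$, $s_{13}s_{24}$ and $s_{14}s_{23}$ of ${\cal D}_1$ span the quadratics in $s,t$. Hence a polynomial in $s,t$ of degree $m\ge2\sigma$ lies in ${\cal D}_\sigma$. A regular one of degree $m<2\sigma$ is divisible by $s^k$ with $k=2\sigma-m$, and by crossing it is divisible by $(stu)^k\propto G^k$. The quotient has degree $2(\sigma-2k)$, so it lies in ${\cal D}_{\sigma-2k}$.

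## Amplitudes from Factorization

A soft four-point amplitude need not be regular. To decide when this is consistent we compare the two orders of a double soft limit. The argument combines the double-soft idea of [16] with a residue relation of the kind used in [2].

### Definition of Sum Rule

Fix the flavors $a,b$ of legs 1 and 2. Let $w$ be the least weight occurring in $A_4^{abce}$ for any $c,e$. Among monomials of that weight, take $s^kt^l$ with least $k$, and call its coefficient $T_{ce}$. Let $T_j$ denote the action of the matrix $T$ on the flavor of leg $j$.

**Lemma 2.** *If all amplitudes are soft and $w<2\sigma$, then for every $n\ge4$ and every null $q$,*

$$\sum_{j=1}^n(q\cdot p_j)^{l-1}\,T_jA_n=0. \tag{4}$$

*Proof.* Consider $A_{n+2}$ with two soft momenta $z_1q_1$ and $z_2q_2$, of flavors $a$ and $b$. Let the $n$ hard momenta depend analytically on $z_1,z_2$, starting from a generic point of $X_n$. At that point set $x_j=2q_1\cdot p_j$, $y_j=2q_2\cdot p_j$ and $\gamma=2q_1\cdot q_2$.

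The only singular diagrams attach both soft legs and one hard leg $j$ to a quartic vertex. No diagram contains two such propagators. Up to regular terms, the vertex can be replaced by $A_4$, and the rest of the diagram tends to $A_n$.

Expand $A_{n+2}=\sum_rF_r(z_1,z_2)$, with $F_r$ homogeneous of degree $r$. Each $F_r$ is rational, with poles only at $x_jz_1+y_jz_2=0$. Softness on the two legs makes each $F_r$ both ${\cal O}(z_1^\sigma)$ and ${\cal O}(z_2^\sigma)$. Since $w$ is the least weight, up to an overall sign

$$F_{w-1}=\text{polynomial}+\sum_j\ \sum_{2k'+l'=w}\frac{(\gamma z_1z_2)^{k'}(x_jz_1)^{l'}}{x_jz_1+y_jz_2}\,T^{(k')}_jA_n,$$

where $T^{(k')}$ is the coefficient of $s^{k'}t^{l'}$.

The function $F_{w-1}(z,1)/z^\sigma$ is regular at $z=0$. At infinity it is ${\cal O}(z^{w-1-2\sigma})$, hence ${\cal O}(z^{-2})$. Its residues therefore sum to zero:

$$\sum_j\sum_{2k'+l'=w}\gamma^{k'}\left(-\frac{y_j}{x_j}\right)^{k'+l'-\sigma}x_j^{\,l'-1}\,T^{(k')}_jA_n=0.$$

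Divide by $\gamma^k$ and let $q_2\to q_1$. Only $k'=k$ survives, giving Eq. (4). Every step holds order by order in the derivative expansion. ∎

### Results

The sum rule has three consequences, according to the value of $l$.

**(a) $l\ge3$ is impossible.** Take $n=4$. For generic kinematics, $q\cdot p_1$, $q\cdot p_2$ and $q\cdot p_3$ take arbitrary values as $q$ ranges over the null cone. The four functions $(q\cdot p_j)^{l-1}$ are then linearly independent, so $T_4A_4=0$. The coefficient of $s^kt^l$ in this equation, for flavors $a,b$, is $TT^{\mathsf T}=0$. Since $T$ is real, $T=0$, a contradiction.

**(b) If $l=2$, then $T\propto1$.** Exchanging legs 3 and 4 shows that $T$ is symmetric. In an eigenbasis, Eq. (4) reads $(\sum_j\tau_jp_j)A_n=0$, where $\tau_j$ is the eigenvalue on leg $j$. The first factor vanishes identically on $X_n$ only if all $\tau_j$ agree. Different eigenspaces thus have no mixed amplitudes, and connectedness gives the claim.

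**(c) If $l=1$, then every $A_n$ is invariant under the flavor generator $T$.** This is Eq. (4) itself.

Now suppose $A_4$ is not regular. Over all flavors, choose a monomial of least weight, and among these one of least $k$. The part of $A_4$ of degree $k+l$ is divisible by $s^k$. By crossing it is divisible by $(stu)^k$, so $l\ge2k$. Together with $l\le2$, $k+l\ge\sigma$ and $2k+l<2\sigma$, this leaves

$$(\sigma;k,l)=(1;0,1),\quad(2;0,2),\quad(3;1,2). \tag{5}$$

In particular, $A_4$ is always regular for $\sigma\ge4$. In each case of Eq. (5) we now identify the lowest term of $A_4$ and a flavor algebra $\mathfrak h$ that preserves all amplitudes. We also show that the rest of $A_4$ is regular.

**Case: $\sigma=1$**

Exchanging legs 2 and 3 shows that the linear part is

$$R^{abce}\,t+R^{acbe}\,s. \tag{6}$$

Exchanging legs 3 and 4 gives antisymmetry of $R$ in the last pair and the cyclic identity. Exchanging the two pairs of legs gives pair symmetry. So $R$ is an algebraic curvature tensor.

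By (c), all amplitudes, and hence $R$ itself, are invariant under the span $\mathfrak h$ of the matrices $R^{ab}$. By Cartan's construction [17], such a tensor is the curvature of a Riemannian symmetric space with holonomy algebra $\mathfrak h$. Up to the sign convention for $R$, Eq. (6) is the amplitude of the corresponding sigma model [8]. All other terms have weight at least two.

**Case: $\sigma=2$**

By (b), the coefficient of $t^2$ is $\kappa^{ab}\delta^{ce}$. Pair symmetry forces $\kappa^{ab}\propto\delta^{ab}$. A quadratic in $s,t$ is fixed by its values on the lines $s=0$, $t=0$ and $u=0$. By crossing, the quadratic part is therefore

$$\lambda\left(\delta^{ab}\delta^{ce}\,tu+\delta^{ac}\delta^{be}\,su+\delta^{ae}\delta^{bc}\,st\right),\qquad\lambda\ne0. \tag{7}$$

The only other monomial of weight below four is $t^3$. Its coefficient is antisymmetric in $a,b$, so take $a\ne b$. The least weight is then three, and (a) excludes $t^3$.

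The remaining weight-three term is $\lambda(\delta^{ae}\delta^{bc}-\delta^{ac}\delta^{be})\,st$. By (c), all amplitudes are invariant under $\mathfrak h=\mathfrak{so}(N)$.

**Case: $\sigma=3$**

The cubic part is $\lambda^{abce}\,stu$, with $\lambda^{abce}$ totally symmetric. By (b) and pair symmetry, $\lambda^{abce}\propto\delta^{ab}\delta^{ce}$. This is totally symmetric only for $N=1$, so $\mathfrak h=0$.

The amplitude is then a series in $(s^2+t^2+u^2)^i(stu)^j$, whose least weight is $2i+4j$. Besides $stu$, the only soft term of weight below six is $(s^2+t^2+u^2)^2$. It contains $t^4$, which our choice of least $k$ excludes.

## Amplitudes from Symmetries

We need the tree-level soft theorem of [2] in the following form. We include a short proof.

**Lemma 3.** *Suppose there are no cubic vertices. Suppose that, for every harmonic polynomial $h^a(x)$ of degree below $\sigma$, the action is invariant under $\delta\phi=h+\Delta_h[\phi]$. Here $\Delta_h$ is local, polynomial in $x$ and at least quadratic in $\phi$. Then all amplitudes are soft.*

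*Proof.* Let $\Phi$ be the perturbative solution generated by generic plane waves $p_2,\dots,p_{n-1}$, kept to first order in each. Let $\Psi=e^{izq\cdot x}+\dots$ solve the equation linearized about $\Phi$. Without cubic vertices, $\Psi$ has no term linear in the hard waves and is analytic at $z=0$.

The coefficient of $z^k$ in $\Psi$ solves the linearized equation and begins with $h=(iq\cdot x)^k/k!$. For $k<\sigma$, so does $h+\Delta_h[\Phi]$. The two agree, because $\Box$ is invertible on polynomials times $e^{ip\cdot x}$ when $p^2\ne0$.

The term of $\Psi(0)$ containing all the hard waves is $B/p_n^2$, where $B$ is the amplitude with leg $n$ off shell. Hence $B=p_n^2C+{\cal O}(z^\sigma)$, with $C$ built from the $\Delta_h[\Phi]$. Neither $B$ nor $C$ has a pole at $(p_2+\dots+p_{n-1})^2=0$, since there are no cubic vertices and $\Delta_h$ has no linear term. Setting $p_n^2=0$ gives Eq. (1). ∎

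Each row of Table I comes with a metric $g$, a covariant derivative $\nabla$ and a tensor $K=\partial^\sigma\phi+{\cal O}(\phi^2)$. A *covariant operator* is $\sqrt{|g|}$ times an $\mathfrak h$-invariant contraction of factors $\nabla\cdots\nabla K$. The volume form may be used in the contraction. Every $\mathfrak h$-invariant element of ${\cal D}_\sigma$ is the leading vertex of such an operator.

We check two properties for each row.

- **(A)** Its Lagrangians satisfy the hypotheses of Lemma 3.
- **(B)** Every Bose symmetric, $\mathfrak h$-invariant contact term allowed by Lemma 1 is the leading vertex of a combination of its terms.

For (B), only degrees $D<n\sigma$ remain to be considered. By averaging, we may take $U$ in (2) to be $\mathfrak h$-invariant. We may also take it symmetric under permutations of legs, or antisymmetric if it multiplies $E$.

**Case: Free seed**

Here $g=\eta$, $K=\partial^\sigma\phi$ and $\mathfrak h=0$. Using momentum conservation alone, each vertex (2) is ${\cal O}(p_i^\sigma)$ on every leg. This is invariance of the action under shifts by polynomials of degree below $\sigma$. The kinetic term is invariant when the polynomial is harmonic. So (A) holds with $\Delta_h=0$, and (B) is immediate.

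**Case: $\sigma=1$**

Take $g=\eta$ and $K=\partial_\mu\phi^a$, with the pulled-back Levi-Civita connection. Tensors invariant under $\mathfrak h$ extend to parallel tensors on the symmetric space. In normal coordinates the metric is even and the broken isometries are $\delta\phi=h+{\cal O}(\phi^2)$.

The only term with $D<n$ is $E$ times an invariant antisymmetric flavor tensor. This tensor extends to a parallel, hence closed, $(d+1)$-form. A local primitive of that form is the Wess-Zumino-Witten term. It changes by an exact form under isometries and has the required vertex.

**Case: $\sigma=2$**

Take the induced metric of a brane of codimension $N$:

$$g_{\mu\nu}=\eta_{\mu\nu}+\alpha\,\partial_\mu\phi^a\partial_\nu\phi^a,\qquad{\cal L}=\alpha^{-1}\big(\sqrt{|g|}-1\big). \tag{8}$$

Let $K^a_{\mu\nu}$ be the second fundamental form. Expanding $\cal L$ gives Eq. (7) with $\lambda\propto\alpha$. The ambient isometries act as $\delta\phi^a=h^a+\alpha\phi^b\,\partial h^b\cdot\partial\phi^a$.

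The terms with $D<2n$ are $G$ times a constant symmetric tensor, and $EU$ with $U$ linear in every momentum. The first kind is completed by the known brane Galileons [18], as we now check.

For even $n$, the invariant symmetric tensor is a symmetrized product of $\delta^{ab}$. Consider the Lovelock term

$$\sqrt{|g|}\;\delta^{\mu_1\cdots\mu_{n-2}}_{\nu_1\cdots\nu_{n-2}}R^{\nu_1\nu_2}{}_{\mu_1\mu_2}\cdots R^{\nu_{n-3}\nu_{n-2}}{}_{\mu_{n-3}\mu_{n-2}}. \tag{9}$$

Its metric variation is a nonzero multiple of the same expression with one more index pair, contracted with $\delta g$ [19]. Apply this to $\alpha\partial_\alpha$ for any metric $g=\eta+\alpha\,\partial Y\cdot\partial Y$. The Gauss equation gives $R\sim\alpha\,\partial\partial Y\cdot\partial\partial Y$ at lowest order. So the action starts with $n$ fields, and the generalized Kronecker delta contracts their momenta to

$$(p_1\wedge p_3\wedge\dots\wedge p_n)\cdot(p_2\wedge p_3\wedge\dots\wedge p_n)=-G.$$

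The vertex is thus proportional to

$$G\sum_{\text{pairings}}(Y_1\cdot Y_2)\cdots(Y_{n-1}\cdot Y_n). \tag{10}$$

Here $Y=\phi^a$, so $Y_i\cdot Y_j=\delta^{a_ia_j}$, as required.

For odd $n$, an invariant symmetric tensor exists only if $N=1$. Let $e_m$ be the $m$-th elementary symmetric polynomial of a matrix, and put $\Pi=\partial\partial\phi$. We use $\sqrt{|g|}\,e_{n-2}(K)$. Since $K^\mu{}_\nu=\partial_\nu(\partial^\mu\phi/\sqrt{|g|})$, the factor $e_{n-2}(K)$ is a total derivative. The action therefore begins with the Galileon $\frac\alpha2(\partial\phi)^2e_{n-2}(\Pi)$, whose vertex is proportional to $G$.

In the second kind of term, $n=d+1$ is even and $U$ is the antisymmetrization of $\tau^{a_1\cdots a_n}(p_1\cdot p_2)\cdots(p_{n-1}\cdot p_n)$. We may take $\tau$ antisymmetric within each pair and symmetric among pairs. It is then an invariant polynomial on $\mathfrak{so}(N)$.

The connection on the normal bundle begins with ${\cal A}^{ab}\propto\partial_\mu\phi^{[a}\,\mathrm d\,\partial^\mu\phi^{b]}$. Its Chern-Simons form $\tau({\cal A},\mathrm d{\cal A},\dots,\mathrm d{\cal A})+\dots$ has vertex $EU$. An ambient isometry rotates the normal frame, so this form changes by an exact form.

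**Case: $\sigma=3$**

The seed is the special Galileon,

$${\cal L}=-\sum_{k\ge0}\frac{(-\alpha)^k}{2k+2}\,\phi\,e_{2k+1}(\Pi). \tag{11}$$

Its quartic amplitude is proportional to $\alpha\,stu$. In every dimension, its action is invariant under $\delta\phi=h+\frac\alpha2\,\partial_\mu\partial_\nu h\,\partial^\mu\phi\,\partial^\nu\phi$ for harmonic $h$ of degree at most two [3].

We use the geometric description of [20]. Set $y=\partial\phi$, $\theta=\partial\partial h$ and $\beta^2=-\alpha$. The quadratic part of $h$ moves the graph of $y(x)$ by

$$x\pm\beta y\to e^{\pm\beta\theta}(x\pm\beta y).$$

This preserves $\mathrm dx^2+\alpha\,\mathrm dy^2$ and $\mathrm dx\wedge\mathrm dy$. Consequently $g=\eta+\alpha\Pi^2$ and $K_{\mu\nu\rho}=\partial_\mu\partial_\nu\partial_\rho\phi$ are tensors on the graph.

There are four candidates with $D<3n$.

1. $GU$ with $U\in{\cal D}_1$ of degree $n$. Symmetry makes $U$ the sum over pairings of products of $p_i\cdot p_j$. This is Eq. (10) with $Y=\partial\phi$, so the Lovelock term (9) completes it.
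2. $GU$ with $U\in{\cal D}_1$ of degree $n+1$. Apart from terms containing $\Box\phi$, this $U$ is the vertex of $\partial\phi\cdot\partial\big[((\partial\phi)^2)^{(n-1)/2}\big]$. It vanishes on shell after integration by parts.
3. $EGU$ with $U$ antisymmetric of degree at most two. Such a $U$ is zero.
4. $EU$ with $U$ antisymmetric and quadratic in every momentum.

In the last case, $U$ is a sum of antisymmetrized products of cycles $s_{12}s_{23}\cdots s_{\ell1}$. A product drops out if it is fixed by an odd permutation. This happens under rotation of an even cycle, reflection of a cycle with $\ell\equiv3\pmod4$, or exchange of two equal odd cycles. Cycles of length one vanish on shell. The lengths must therefore be distinct members of $\{5,9,13,\dots\}$ with sum $d+1$.

For each such set of lengths, define on the space of matrices $\Pi$ the form

$$\Omega=\bigwedge_j\operatorname{tr}\big(W^{-1}\mathrm dW\big)^{\ell_j},\qquad W=(1+\beta\Pi)(1-\beta\Pi)^{-1}. \tag{12}$$

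Up to a constant it equals the real form $\bigwedge_j\operatorname{tr}(g^{-1}\mathrm d\Pi)^{\ell_j}$. It is closed by the Maurer-Cartan equation. It is invariant because $W=\partial(x+\beta y)/\partial(x-\beta y)$ transforms as $W\to e^{\beta\theta}We^{\beta\theta}$.

The Poincaré lemma gives a Lorentz invariant primitive $\omega$ near $\Pi=0$. The variation of $\omega$ is closed, hence exact, so its pullback to spacetime defines an invariant action. Up to a total derivative and a constant, the leading term is $\operatorname{tr}(\Pi\,\mathrm d\Pi^{\ell_1-1})\wedge\bigwedge_{j>1}\operatorname{tr}(\mathrm d\Pi)^{\ell_j}$. Its vertex is $EU$, as required.

### Proof of the Theorem

The "if" direction follows from (A) and Lemma 3.

For the converse, take a connected soft theory. If $A_4$ is regular, choose the free seed. Otherwise choose the seed that matches the lowest term of $A_4$, as found after Eq. (5).

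Suppose that a member ${\cal L}'$ of this family agrees with the given theory in all vertices with fewer than $n$ legs. For $n=4$ we take the seed itself. The difference $A_n-A_n'$ is then a contact term. It is soft by (A) and Lemma 3, and it is invariant under $\mathfrak h$.

This difference satisfies the conclusion of Lemma 1: directly if $n\ge5$, and by regularity if $n=4$. By (B), we can add terms to ${\cal L}'$ that cancel it without changing lower vertices. The two $n$-leg vertices now agree on shell, and a field redefinition makes them equal. Induction on $n$ completes the proof. ∎

## Conclusion

We have shown that soft behavior of all tree amplitudes is equivalent to one of four types of nonlinear symmetry, and we have listed the Lagrangians. Three consequences extend earlier results.

First, the periodic table holds for all $d\ge4$ and arbitrary flavors. A vertex (2) has $D\ge\sigma(n-1)$, so

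$$\rho\ge\sigma+\frac{\sigma-2}{n-2}.$$

Consider the connected interacting theories of fixed $\rho$ that are non-trivial in the sense of [2], meaning $\sigma>\rho$ or $\sigma=\rho>1$. They are exactly:

- sigma models, with $(\rho,\sigma)=(0,1)$;
- Wess-Zumino-Witten vertices, with $\big(\frac{d-2}{d-1},1\big)$;
- DBI, with $(1,2)$;
- multi-field Galileons, with $(2,2)$;
- the single special Galileon, with $(2,3)$.

Second, for one scalar the bootstrap closes at six points. The series

$$A_4=\sum_{i,j}c_{ij}\,(s^2+t^2+u^2)^i(stu)^j$$

belongs to a soft theory if and only if $c_{ij}=0$ whenever $i+2j<\sigma$. The only exceptions are $c_{10}$ for $\sigma=2$ and $c_{01}$ for $\sigma=3$, which are free. For $N=1$ the proof uses Lemma 2 only through $A_6$. Hence, if $A_4,\dots,A_m$ are soft for some $m\ge6$, the higher vertices can always be chosen to make every amplitude soft.

Third, the theorem resolves the reported mismatch between soft limits and special Galileon symmetry. If $\sigma=3$ and $c_{01}\ne0$, the symmetry holds at every derivative order. In $d=4$, the fourteen-derivative five-point amplitude

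$$\epsilon(p_1,p_2,p_3,p_4)\sum_{\pi\in S_5}\operatorname{sgn}(\pi)\,s_{\pi_1\pi_2}s_{\pi_2\pi_3}s_{\pi_3\pi_4}s_{\pi_4\pi_5}s_{\pi_5\pi_1}$$

was found by the bootstrap [5] but excluded in [10] because no invariant operator produces it. It is the Wess-Zumino term (12) with $\ell=5$. The theorem also allows both twelve-derivative quartic couplings, since both lie in ${\cal D}_3$. On this point it disagrees with the six-point recursion test of [5], as discussed in [10].

Our results concern tree amplitudes of massless scalars with a common lower bound $\sigma$ on the soft degree. We have not treated loops, spin, masses, $d\le3$, or the finer classification in which different flavors are assigned different $\sigma$.
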